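\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Wavepacket preservation beyond all orders in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hamiltonian systems of nonlinear Klein--Gordon equations on the line, with any number of bands and a smooth nonlinearity of either sign that allows no three-wave decay. The small parameter is the total wave action $\e$. We prove that the spectrum of every small smooth solution is \emph{frozen}: for every $K$, the distribution of action over wave numbers is preserved for times $\e^{-K}$, down to an essentially optimal resolution. In particular, multi-wavepackets are preserved for such times, with no resonance invariance condition. For a scalar equation we also prove that a wavepacket keeps its Nonlinear Schr\"odinger scaling, and that small oscillons of every focusing equation, including the $\phi^4$ model, are orbitally stable for times $\e^{-K}$. The key element is a family of frequency cutoffs, built from a convex envelope of the solution's own spectrum, which never cut through a bound state.
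\end{abstract}

\section{Introduction}

This paper asks how long a wavepacket, or a system of wavepackets, keeps its identity in a lossless nonlinear dispersive medium. Our model is the system
\begin{equation}\label{KG}
\partial_t^2u_n-\partial_x^2u_n+m_n^2u_n+\partial_{u_n}F(u)=0,\qquad n=1,\dots,J,\quad x\in\R,
\end{equation}
where (i) $u=(u_1,\dots,u_J)$ is real; (ii) $F\in C^\infty(\R^J)$ and $F(u)=O(|u|^3)$; (iii) the masses are positive, and after a rescaling $m_n\ge1$. Smooth solutions of small energy exist for all times.

Babin and Figotin \cite{BF} proved, for a wide class of systems, that a multi-wavepacket with a resonance invariant spectrum stays concentrated near its initial wave vectors. Their theorem covers a bounded multiple of the nonlinear time. They noted that longer times can be reached if suitable a priori bounds are available. The main obstacle is the focusing case. There the waves form solitons and bound clusters that never disperse, while the continuous spectrum supplies resonances of arbitrarily high order. We overcome this obstacle for (\ref{KG}) under one assumption.

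\begin{condition}[no three-wave decay]\label{cond}
$\partial_{u_a}\partial_{u_b}\partial_{u_c}F(0)=0$ whenever $m_a\ge m_b+m_c$.
\end{condition}

The condition holds for every scalar equation, for every even $F$, and whenever $\max m_n<2\min m_n$.

Let $\omega(\xi)=\jb{\xi}=\sqrt{1+\xi^2}$. The $n$-th band has the dispersion relation $\omega_n(k)=m_n\omega(k/m_n)$. We label its modes by the \emph{reduced wave number} $\xi=k/m_n$, so that the group velocity is $\omega'(\xi)$ in every band. With $\omega_n=\omega_n(-i\partial_x)$, the modal amplitudes are
\[
a_n=\frac{\omega_n^{1/2}u_n+i\omega_n^{-1/2}\partial_tu_n}{\sqrt2},\qquad
\hat a_n(\xi)=\sqrt{\frac{m_n}{2\pi}}\int e^{-im_n\xi x}a_n(x)\,dx .
\]
On $\mathbb C^J$ we always use the norm $|a|^2=\sum m_n|a_n|^2$, and we call $|\hat a(\xi)|^2$ the \emph{action density}. We set
\[
w(\xi)=\jb{\xi}^{2s},\qquad \|a\|_{H^s}^2=\int w|\hat a|^2\,d\xi .
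\]

\begin{theorem}[freezing of the spectrum]\label{T1}
Assume Condition \ref{cond}, and let $K\in\mathbb N$ and $0<\delta\le1/10$. For every sufficiently large $s$ there is $\e_0>0$ with the following property. If $\|a(0)\|_{H^s}^2\le\e\le\e_0$, then for all $|t|\le\e^{-K}$ and all locally Lipschitz functions $b$,
\begin{equation}\label{main}
\Big|\int b(\xi)\big(|\hat a(\xi,t)|^2-|\hat a(\xi,0)|^2\big)d\xi\Big|
\le\e^{3/2-\delta}\sup\frac{|b|}{w}+\e^{2-\delta}\sup\frac{|b'|}{w}.
\end{equation}
If the masses are rationally independent, then (\ref{main}) also holds for each band density $m_n|\hat a_n|^2$ separately.
\end{theorem}

The data need not be localized in space or have any wavepacket structure. When they do have such a structure, it persists. Write $B(\xi,r)=[\xi-r,\xi+r]$.

\begin{corollary}[multi-wavepacket preservation]\label{C1}
Let $0<\varkappa\le1/2$, and let the hypotheses of Theorem \ref{T1} hold with $\delta=\varkappa/5$. Let $\ell\ge\e^{1-\varkappa}$, and let $\xi_1,\dots,\xi_N$ be at mutual distances at least $4\ell$. Suppose the initial action outside $\bigcup_l B(\xi_l,\ell)$ is at most $\nu\e$. Denote by $\mathcal N_l(t)$ the action in $B(\xi_l,2\ell)$. Then for small $\e$ and $|t|\le\e^{-K}$, the action outside $\bigcup_l B(\xi_l,2\ell)$ is at most $(\nu+\e^{\varkappa/2})\e$, and
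\[
\sum\nolimits_l|\mathcal N_l(t)-\mathcal N_l(0)|\le3(\nu+\e^{\varkappa/2})\e .
\]
For rationally independent masses the same holds band by band.
\end{corollary}

No resonance invariance of the carriers $\xi_l$ is assumed, and $N$ may grow as $\e\to0$.

For a single wavepacket we obtain the exact Nonlinear Schr\"odinger (NLS) scaling. Let $J=1$ and $m_1=1$, fix a carrier $k_*$, and put
\begin{gather*}
X(a)=\int\big[\omega(\xi)-\omega(k_*)-\omega'(k_*)(\xi-k_*)\big]|\hat a|^2d\xi,\\
\|a\|_*^2=\e^{-1}\|a\|_{L^2}^2+\e^{-3}X(a).
\end{gather*}
The weight in $X$ is comparable to $\min(|\xi-k_*|^2,|\xi-k_*|)$. For $a=\e A(\e x)e^{ik_*x}$ with $A\in H^1$, we have $\|a\|_*^2\to\|A\|_{L^2}^2+\frac12\omega''(k_*)\|A'\|_{L^2}^2$ as $\e\to0$. Thus $\|\cdot\|_*$ is the energy norm of the envelope.

\begin{theorem}[preservation of the NLS scaling]\label{T2}
Let $J=1$, $m_1=1$ and $K\in\mathbb N$. There is $s$ such that for all $k_*\in\R$ and $C_0\ge1$ there are $C_1,\e_0>0$ with the following property. If $\e\le\e_0$,
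\begin{equation}\label{hyp}
\|a(0)\|_*\le C_0\quad\text{and}\quad\|a(0)\|_{H^{2s}}^2\le C_0\e,
\end{equation}
then $\|a(t)\|_*\le C_1$ for $|t|\le\e^{-K}$.
\end{theorem}

At $k_*=0$ the NLS equation has the Hamiltonian
\[
\mathcal H(A)=\tfrac12\|A'\|_{L^2}^2+\mu_0\|A\|_{L^4}^4,\qquad
\mu_0=\tfrac1{16}F^{(4)}(0)-\tfrac5{48}F'''(0)^2 .
\]
In the focusing case $\mu_0<0$ it has the ground state $Q=(2|\mu_0|)^{-1/2}\operatorname{sech}$. The corresponding waves of (\ref{KG}) are called \emph{oscillons}.

\begin{theorem}[stability of oscillons]\label{T3}
In Theorem \ref{T2} let $k_*=0$ and $\mu_0<0$. For every $\nu>0$ there are $\nu',\e_1>0$ such that if $\e\le\e_1$, (\ref{hyp}) holds and $\|a(0)-\e Q(\e\,\cdot)\|_*\le\nu'$, then
\[
\inf_{\theta,y\in\R}\big\|a(t)-e^{i\theta}\e Q(\e(\cdot-y))\big\|_*\le\nu\qquad\text{for }|t|\le\e^{-K}.
\]
\end{theorem}

For the $\phi^4$ model near a vacuum, $F=\frac12u^3+\frac18u^4$ and $\mu_0=-\frac34$. Theorem \ref{T3} therefore applies to it, as it does to $u_{tt}-u_{xx}+u=u^3$.

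We now compare these statements with earlier work. The NLS approximation was justified for times $O(\e^{-2})$ in \cite{Ka,KSM}. On large periodic domains it was extended to somewhat longer times in \cite{FG}. The difficulty of going further on the line is discussed in \cite{BeG}. On bounded domains, normal forms give long-time results such as \cite{BG,BCP}, but these use the discreteness of the spectrum. Delort's global theory \cite{De} requires smallness in a weighted norm, which excludes the wavepackets considered here.

The closest work is that of Ifrim and Tataru on cubic Schr\"odinger flows with phase rotation symmetry and non-localized data. They obtain global dispersive bounds in the defocusing case \cite{IT1}. In the focusing case \cite{IT2} they obtain, in terms of our $\e$, bilinear bounds for times $\e^{-3}$ and a lifespan $\e^{-4}$.

Segur and Kruskal \cite{SK} predicted that small $\phi^4$ oscillons radiate exponentially slowly. Special solutions with exponentially small tails were constructed in \cite{GS,GGSZ}, but those constructions do not give stability under perturbations of the data. Theorem \ref{T3} gives, for an open set of data, a lifetime beyond any prescribed power of $\e$. We do not reach the exponential lifetime expected for analytic $F$. Our theorems also say nothing about phases or positions, and they concern a narrower class of equations than \cite{BF}.

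Several ingredients are borrowed. The functional in Section 6 is of Glimm \cite{Gl} and interaction Morawetz \cite{CKSTT,PV} type, and its frequency-localized use follows \cite{IT1,IT2}. The convex envelope in Section 5 is a one-dimensional partial balayage \cite{GuS}, and it also occurs in sticky particle dynamics \cite{BrG}. That conservation of charge and dipole moment can freeze a dilute system is known for lattice models \cite{MKH,Po}.

Section 2 explains the scales and the mechanism. Section 3 fixes the notation and examines the resonances. Section 4 reduces (\ref{KG}) to a sum of elementary interactions. Section 5 introduces the contact sets of the spectrum, and Section 6 proves the main estimate. The theorems are proved in Section 7.

\section{Preliminary discussion and examples}

\subsection{The scales}

In the notation of \cite{BF}, a wavepacket in a cubic medium has amplitude $\varrho^{1/2}$ and width $\beta^{-1}$. Its action is $\e\sim\varrho/\beta$. Theorem \ref{T1} thus covers the regime $\varrho\ll\beta$, and the NLS scaling is $\varrho=\beta^2$.

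The exponent $2$ in (\ref{main}) cannot be increased. Indeed, for $u_{tt}-u_{xx}+u=u^3$ the NLS approximation \cite{KSM} gives $|\hat a(\xi,t)|\approx|\hat A((\xi-k_*)/\e,\e^2t)|$, and $|\hat A|$ is in general not constant in time. For $b(\xi)=\e b_0((\xi-k_*)/\e)$ with a suitable bump function $b_0$, the left side of (\ref{main}) is then of order $\e^2$.

\subsection{The mechanism}

This subsection is informal. Waves with different velocities pass through each other, and an interaction functional bounds their total interaction. To use such a functional one cuts the spectrum into windows. A fixed cut may pass through the spectrum of a soliton, however, and then the errors grow linearly in time.

A bound state whose spectrum has width $r$ carries action at least of order $r$. Hence there is no bound state near a wave number where the averaged action density is small at every scale. Moreover, self-interaction conserves action and momentum, so it changes the second primitive $U$ of the density only locally. The points where a parabola of small curvature $\eta$ touches $U$ from above have low density at all scales, and the interactions inside bound clusters do not move them. We cut at these points.

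The interactions across the cuts are then bounded by $\e^2$ plus roughly $\eta$ times the corresponding quantity for a slightly larger $\eta$. Iterating this inequality gains any power of $\e$.

\section{Conditions and definitions}

\subsection{Parameters and frequency localization}

Given $K$ and $\delta$, set
\[
M=2K+12,\quad j_*=1+\lceil4(K+2)/\delta\rceil,\quad\tau=\e^{K+5},\quad\Lambda=\e^{-\gamma},\quad L=\Lambda^4 .
\]
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\e$, of time, and of the solution and its decomposition. We write $A\prec B$ if $A\lesssim\Lambda^{C'}B$, where $C'$ \emph{depends only on $K$ and $\delta$}.

Only finitely many exponents $C'$ occur. We first choose $\gamma>0$ so that $\gamma C'\le\delta/5$ for all of them. We then choose $s\ge1+(K+5)/\gamma$, and finally $\e_0$. In particular, $A\prec B$ implies $A\le\e^{-\delta/4}B$.

Let $r_0$ and $R$ be the largest powers of $2$ not exceeding $\tau$ and $L^{-5}$ respectively. A \emph{scale} is a power of $2$ in $[r_0,R]$. The number of scales is $\prec1$, and $R^{-1}\prec1$.

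Let $\chi$ be a smooth even function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi_{r,\alpha}$, $\alpha\in r\Z$, be a smooth partition of unity made of translates and dilates of one function, with $\psi_{r,\alpha}$ supported in $B(\alpha,r)$. The operator $b(D)$ multiplies $\hat z(\xi)$ by $b(\xi)$. Put
\[
P_r(x)=\frac{r}{\pi(1+r^2x^2)},\qquad\cP_r=\sum_{\text{scales }d\le r}P_d .
\]
Since $P_d*P_r=P_{dr/(d+r)}\le2P_{\min(d,r)}$, we have
\begin{equation}\label{Pois}
P_r*\cP_r\le2\cP_r,\qquad P_d*\cP_r\prec\cP_r\quad\text{for all scales }d,r .
\end{equation}
For a function $z$ we write $\rho=|\hat z|^2$, $\rho(B)=\int_B\rho$, and
\[
z_{r,\alpha}=\psi_{r,\alpha}(D)z,\qquad
E_{r,\alpha}=\Big(P_r*\sum_{|\alpha'-\alpha|\le100r}|z_{r,\alpha'}|^2\Big)^{1/2}.
\]
From $P_r(x+y)\le2\jb{ry}^2P_r(x)$ and $P_r\le r$ we get
\begin{equation}\label{env}
E_{r,\alpha}(x+y)\lesssim\jb{ry}E_{r,\alpha}(x),\qquad E_{r,\alpha}^2\lesssim r\rho(B(\alpha,101r)).
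\end{equation}

\begin{lemma}[Lipschitz multipliers]\label{Lmult}
Let $b$ be a scalar or diagonal matrix function supported in $B(\alpha,50r)$, with $|b|+r|b'|\le1$. Then $|b(D)g|^2\lesssim P_r*|g|^2$ for every $g\in L^2$, and $|b(D)z|\lesssim E_{r,\alpha}$.
\end{lemma}

\begin{proof}
By Plancherel's theorem, the kernel $\check b$ satisfies $\int|\check b(y)|^2\jb{ry}^2dy\lesssim r$. The Cauchy--Schwarz inequality gives the first bound. Applying it to the pieces $z_{r,\alpha'}$ gives the second.
\end{proof}

\subsection{Nonlinear part and resonances}

Write $\hat z_{n,+}=\hat z_n$ and $\hat z_{n,-}=\overline{\hat z_n}$. A \emph{monomial} of degree $p\ge3$ is a functional
\begin{equation}\label{mono}
\int\mu(\vec\xi\,)\prod_{i=1}^p\hat z_{n_i,\zeta_i}(\xi_i)\;\boldsymbol\delta\Big(\sum_iq_i\xi_i\Big)d\vec\xi,\qquad q_i=\zeta_im_{n_i},\quad\zeta_i=\pm .
\end{equation}
We call the $q_i$ its \emph{charges} and $\Omega=\sum q_i\omega(\xi_i)$ its \emph{phase}. The monomial is \emph{neutral} if $\sum q_i=0$. It is \emph{regular} if its symbol $\mu$ is smooth on $\R^p$ and each derivative of $\mu$ is $\prec1$. Only a number of derivatives depending on $M$ will be used.

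A regular polynomial is a finite sum of regular monomials. The Poisson bracket of regular polynomials is regular. By Young's inequality, the vector field $\nabla Z=\partial Z/\partial\bar z$ of a regular monomial satisfies
\begin{equation}\label{tame}
\|\nabla Z\|_{H^s}\prec\|\hat z\|_{L^1}^{p-2}\|z\|_{H^s},\qquad\|\widehat{\nabla Z}\|_{L^1}\prec\|\hat z\|_{L^1}^{p-1}.
\end{equation}

Let $A$ be a self-adjoint operator that acts separately on each band. The contribution of a monomial $Z$ to the rate of change of $(Az,z)$ under a Hamiltonian flow is
\begin{equation}\label{br}
\{Z,A\}=i\sum_{l=1}^pq_l\,Z(z,\dots,Az,\dots,z).
\end{equation}
Here $Az$ stands in the $l$-th slot of the multilinear form (\ref{mono}), and the inner product is the one associated with $|z|^2=\sum m_n|z_n|^2$.

System (\ref{KG}) reads $i\partial_ta=\nabla H(a)$, where
\[
H=H_2+\int F(u)\,dx,\qquad H_2=\int\omega|\hat a|^2d\xi,\qquad u_n=(2\omega_n)^{-1/2}(a_n+\bar a_n).
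\]
The momentum $\int\xi|\hat a|^2d\xi$ is also conserved. The Taylor terms of $\int F(u)\,dx$ are regular. By Condition \ref{cond}, the masses in each cubic term satisfy the strict triangle inequalities. In particular, no cubic term is neutral.

\begin{lemma}[resonances]\label{Lres}
Consider a non-neutral monomial of degree $p\le M$, which for $p=3$ has the charges of a cubic term of $H$. Suppose that $\sum q_i\xi_i=0$, that at most two of the $|\xi_i|$ exceed $2\Lambda$, and that $|\Omega|\le2\Lambda^{-2}$. Then $p\ge4$, and $p\ge5$ if $J=1$. Moreover, no interval of length $\Lambda^{-2}$ contains $p-1$ of the $\xi_i$.
\end{lemma}

\begin{proof}
Suppose $p=3$, or $p=4$ and $J=1$. If all charges have the same sign, then $|\Omega|\ge1$. Otherwise one charge, say $q_p$, has sign opposite to the rest, and $\sum_{i<p}|q_i|>|q_p|$. With $\xi_i=\sinh\theta_i$,
\[
\Big(\sum_{i<p}|q_i|\jb{\xi_i}\Big)^2-q_p^2\jb{\xi_p}^2
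=\sum_{i,l<p}|q_iq_l|\cosh(\theta_i-\theta_l)-q_p^2
\gtrsim\frac{\max_{i<p}\jb{\xi_i}}{\min_{i<p}\jb{\xi_i}} .
\]
Hence $|\Omega|\gtrsim1/\min_{i<p}\jb{\xi_i}$. If this minimum is at most a large constant times $\Lambda$, then $|\Omega|\gtrsim\Lambda^{-1}$. If it is larger, then $|\xi_p|\le2\Lambda$ and $|\Omega|\ge1$. Both cases contradict the hypothesis.

Now let $p\ge4$, and let $\xi_1,\dots,\xi_{p-1}$ lie within $\Lambda^{-2}$ of some $\xi$. Then $|\xi|\lesssim\Lambda$. The number $\lambda=-\sum_{i<p}q_i/q_p$ belongs to a fixed finite set and differs from $1$. We have
\[
\Omega=q_p\big(\jb{\lambda\xi}-\lambda\jb{\xi}\big)+O(\Lambda^{-2}).
\]
The expression in parentheses is at least $1$ if $\lambda\le0$. If $\lambda>0$ it equals $(1-\lambda^2)/(\jb{\lambda\xi}+\lambda\jb{\xi})$. So $|\Omega|\gtrsim\Lambda^{-1}$, again a contradiction.
\end{proof}

\section{Reduction to a standard framework}

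From now on we consider a solution satisfying
\begin{equation}\label{boot}
\|a(t)\|_{H^s}^2\le4\e\quad\text{for }0\le t\le T,\qquad T\le\e^{-K}.
\end{equation}
This assumption is removed in Section 7.1. Negative times are handled by time reversal.

\subsection{Normal form}

\begin{proposition}[normal form]\label{Pnf}
There is a symplectic change of variables $z=\Phi(a)$ on the ball $\|a\|_{H^s}^2\le9\e$ that preserves the momentum and satisfies
\[
H(a)=H_2(z)+Z(z)+\mathcal R(z),\qquad|\mathcal R|+\|\nabla\mathcal R\|_{H^s}\le\tau .
\]
Here $Z=Z_3+\dots+Z_M$ is a real regular polynomial, and the symbols of its non-neutral monomials are supported in $|\Omega|\le2\Lambda^{-2}$. Furthermore,
\begin{equation}\label{Phi}
\|\Phi^{\pm1}(y)-y\mp\Phi_2(y)\|_{H^s}\prec\|\hat y\|_{L^1}^2\|y\|_{H^s},
\end{equation}
where $\Phi_2$ is the Hamiltonian vector field of a regular cubic polynomial. In particular, $\|z-a\|_{H^s}\prec\e$.
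\end{proposition}

\begin{proof}
This is Birkhoff's procedure, as in \cite{BG}. Expand $F$ to order $M$ and treat the degrees $p=3,\dots,M$ in turn. Bracketing with $H_2$ multiplies a symbol by $\pm i\Omega$. For each non-neutral monomial of degree $p$, with symbol $\mu$, form the symbol $\pm i\mu(1-\chi(\Lambda^2\Omega))/\Omega$. These symbols define a real regular polynomial $\Xi_p$, and $\{H_2,\Xi_p\}$ is regular too.

By (\ref{tame}), the time-one flow of $\Xi_p$ exists on a slightly larger ball and is $C^1$-close to the identity in $H^s$. It preserves the momentum, because $\Xi_p$ is translation invariant. It replaces $\mu$ by $\mu\chi(\Lambda^2\Omega)$ and otherwise changes only terms of higher degree.

By Taylor's formula, $\mathcal R$ is made of regular polynomials of degree greater than $M$ and of the Taylor remainder of $F$, composed with these flows. Hence $\mathcal R$ and its vector field are $\prec\e^{M/2}$, and so are at most $\tau$. Estimate (\ref{Phi}) follows by integrating (\ref{tame}) along the flows.
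\end{proof}

From here on $z=\Phi(a)$ and $\rho=|\hat z|^2$, so that $\int w\rho\lesssim\e$.

\subsection{Interaction cells}

Let $\Theta_d=\chi\big((\sum_{i<l}(\xi_i-\xi_l)^2)^{1/2}/(L^2d)\big)$. Split each neutral monomial of $Z$ by means of
\[
1=\Theta_{r_0}+\sum_{r_0\le d<R}(\Theta_{2d}-\Theta_d)+(1-\Theta_R).
\]
We discard the piece with $\Theta_{r_0}$. The piece with $\Theta_{2d}-\Theta_d$ is called \emph{near} and has scale $d$. The piece with $1-\Theta_R$, and every non-neutral monomial, is called \emph{far} and has scale $d=R$.

Next split each piece of scale $d$ by the factors $\prod_i\psi_{d,\alpha_i}(\xi_i)$. Discard the terms with at least three centers $\alpha_i$ outside $[-\Lambda,\Lambda]$, and the terms whose symbol vanishes on $\sum q_i\xi_i=0$. The remaining terms $Z_\cc$ are the \emph{cells}. The \emph{hull} of a cell is the smallest interval containing all $B(\alpha_i,10d)$. A near cell has a hull of length $\lesssim L^2d$, and there are finitely many near cells.

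The discarded terms are negligible. In the vector field of a term with three large centers, the second largest input frequency exceeds $\Lambda/2$, and $\int_{|\xi|>\Lambda/2}|\hat z|\lesssim\tau$. In the piece with $\Theta_{r_0}$, all frequencies lie in a common interval of length $\prec r_0$. On such an interval the $L^1$ norm of $\hat z$ is $\prec r_0^{1/2}$, and here $p\ge4$. Young's inequality therefore gives
\begin{equation}\label{eq}
i\partial_tz=\nabla H_2(z)+\nabla\sum\nolimits_\cc Z_\cc(z)+g,\qquad\|g\|_{H^s}\prec\tau .
\end{equation}

The symbol of a cell is smooth on the scale $d$. Hence, writing $z_{n,+}=z_n$ and $z_{n,-}=\bar z_n$,
\begin{equation}\label{ker}
Z_\cc=\iint\Upsilon(y)\prod_iz_{n_i,\zeta_i}(x-y_i)\,dy\,dx,\qquad|\Upsilon(y)|\prec\prod_id\jb{dy_i}^{-M-5}.
\end{equation}
The $i$-th slot sees only frequencies in $B(\alpha_i,d)$. By (\ref{env}) and (\ref{ker}),
\begin{equation}\label{cell}
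|Z_\cc(g_1,\dots,g_p)|\prec\int\prod_iE_{d,\alpha_i}\,dx
\end{equation}
whenever each $g_i$ agrees at these frequencies with a function bounded by $E_{d,\alpha_i}$. We set
\[
w_\cc=\max_iw(\alpha_i),\qquad S_\cc=d\,w_\cc\int\prod_iE_{d,\alpha_i}\,dx,\qquad w_{\alpha\alpha'}=w(\alpha)+w(\alpha').
\]

\begin{lemma}[two transversal pairs]\label{Lpair}
Every cell has degree at least $4$. One can choose two disjoint pairs of its slots whose centers $\alpha,\alpha'$ satisfy $|\alpha-\alpha'|\ge2Ld$ and $w_{\alpha\alpha'}\gtrsim w_\cc$. The choice can be made so that a given pair of centers arises from $\prec1$ cells of scale $d$.
\end{lemma}

\begin{proof}
The degree is at least $4$ by Lemma \ref{Lres}. Take a point of the support of the symbol with $\sum q_i\xi_i=0$, and order it so that $\xi_1\le\dots\le\xi_p$. The pairs $(1,p-1)$ and $(2,p)$ are disjoint, and each spans $p-1$ of the frequencies.

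For a non-neutral cell, both spans are at least $\Lambda^{-2}$ by Lemma \ref{Lres}. For a neutral cell, $\sum q_i(\xi_i-\xi)=0$ for every $\xi$. Hence if $p-1$ frequencies lie in an interval, the remaining one is within a constant times its length. So both spans are $\gtrsim\xi_p-\xi_1\gtrsim L^2d$. This proves the lemma for near cells, where all weights are comparable.

Consider a far cell. Since $\sum q_i\alpha_i=O(R)$, the two largest values of $\jb{\alpha_i}$ are comparable. Call a slot small if $\jb{\alpha_i}$ is at most half the second largest value. If two slots are small, pair them instead with the two largest. Both separations are then at least $1$. Given one of these pairs, the other large center is determined up to $O(1)$ choices by the remaining centers, and these lie in $[-\Lambda,\Lambda]$.

If at most one slot is small, keep the original pairs. Each contains a slot that is not small, and all centers are $O(\Lambda)$.
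\end{proof}

Let $\Pi$ denote the identity. If the masses are rationally independent, $\Pi$ may also be the projection onto one band.

\begin{lemma}[spectral flux]\label{Lflux}
If $|b|+|b'|\le w$, then $|\{Z_\cc,b(D)\Pi\}|\prec S_\cc$. For a near cell this bracket vanishes if $b$ is constant on the hull, or if $b$ is affine on the hull and $\Pi$ is the identity.
\end{lemma}

\begin{proof}
For $\Pi$ equal to the identity, the bracket multiplies the symbol by $i\sum q_lb(\xi_l)$. This vanishes for a near cell and an affine $b$, because $\sum q_l=\sum q_l\xi_l=0$. For independent masses, neutrality forces the charges in each band to sum to zero, so constants give zero in each band.

For a near cell we may thus subtract $b(\alpha_1)$, after which $|b|+d|b'|\prec dw_\cc$ on the hull. For a far cell this bound already holds on each $B(\alpha_i,10R)$, since $R^{-1}\prec1$. Now apply Lemma \ref{Lmult} and (\ref{cell}).
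\end{proof}

\section{Contact sets of the spectrum}

\subsection{The convex envelope}

For $0\le j\le j_*$ define, at each time,
\[
\eta_j=\e^{\delta/2}L^{5j},\qquad U(\xi)=\int(\xi-\xi')_+\rho(\xi')\,d\xi',\qquad\Psi_j=\frac{\xi^2}2-\frac U{\eta_j}.
\]
Note that $\eta_0\le\eta_j\prec\eta_0$. Let $\Psi_j^{**}$ be the largest convex function below $\Psi_j$, and put
\[
\Gamma_j=\{\Psi_j=\Psi_j^{**}\},\qquad V_j=(\Psi_j^{**})' .
\]
We call $\Gamma_j$ the \emph{contact set}, and the components of its complement the \emph{gaps}.

The function $V_j$ is nondecreasing and constant on each gap. It equals $\Psi_j'$ on $\Gamma_j$, since there $\Psi_j^{**}$ lies between $\Psi_j\in C^1$ and a supporting line. For contact points $\xi<\xi'$ this gives
\[
V_j(\xi')-V_j(\xi)=\xi'-\xi-\eta_j^{-1}\rho([\xi,\xi']).
\]
Consequently
\begin{equation}\label{V}
0\le V_j'\le1,\qquad\int(1-V_j')\,d\xi=\frac{\rho(\R)}{\eta_j}\lesssim\e^{1-\delta/2}\ll R .
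\end{equation}
In particular, every gap has length $\lesssim\e^{1-\delta/2}$.

\begin{lemma}[low density at contact points]\label{Llow}
For $\xi_0\in\Gamma_j$ and $y>0$,
\[
\rho(B(\xi_0,y))\le4\eta_jy,\qquad\int_{B(\xi_0,y)}(1-V_{j+1}')\,d\xi\le4L^{-5}y ,
\]
the second bound for $j<j_*$. Let $h=\rho$, or $h=\kappa*\rho$ with $\kappa\ge0$ even, nonincreasing on $\R_+$ and of integral $1$. Then $\int_{B(\xi_0,y)}h\le4\eta_jy$. Moreover, for any nondecreasing $\tilde V$ and any $\xi_1<\xi_2$ in $\Gamma_j$,
\begin{equation}\label{wt}
\int_{\xi_1}^{\xi_2}|\tilde V-V_j|\,h\,d\xi\le4\eta_j\int_{\xi_1}^{\xi_2}|\tilde V-V_j|\,d\xi .
\end{equation}
\end{lemma}

\begin{proof}
Put $U_j=\eta_j(\xi^2/2-\Psi_j^{**})$. Then $U_j\ge U$ and $0\le U_j''\le\eta_j$. The function $\xi^2/2-U_j/\eta_{j+1}$ is convex and lies below $\Psi_{j+1}$. Hence $U\le U_{j+1}\le U_j$, with equality at $\xi_0$.

The second differences of $U$ and $U_{j+1}$ at $\xi_0$ with step $2y$ are therefore at most that of $U_j$, which is at most $4\eta_jy^2$. They are at least $y\int_{B(\xi_0,y)}U''$ and $y\int_{B(\xi_0,y)}U_{j+1}''$ respectively. This gives the first two bounds.

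The function $1_{[-y,y]}*\kappa$ is even, nonincreasing on $\R_+$ and has integral $2y$. Writing it as a superposition of indicators of centered intervals gives the bound for $\kappa*\rho$.

By Lebesgue differentiation, $h\le2\eta_j$ almost everywhere on $\Gamma_j$. On a gap, $\tilde V-V_j$ is monotone. Each superlevel set of its modulus is then a union of at most two intervals adjacent to the ends of the gap. The integral of $h$ over such an interval is at most $4\eta_j$ times its length. Integrating over the levels proves (\ref{wt}).
\end{proof}

\subsection{Interaction rates}

\begin{definition}[admissible pairs and open cells]
Let $r$ be a scale and let $\alpha<\alpha'$ belong to $r\Z$. The pair is \emph{$j$-separated} if $\alpha'-\alpha\ge2^{-j}Lr$ and, when $r<R$, also $\alpha'-\alpha\le2^jL^4r$. A $j$-separated pair is \emph{$j$-admissible} if $r=R$, or if both points lie within $2^jL^4r$ of $\Gamma_j$. We set
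\[
\cD_{j,r}=r\sum_{j\text{-admissible}}w_{\alpha\alpha'}\iint\cP_r(x-y)|z_{r,\alpha}(x)|^2|z_{r,\alpha'}(y)|^2dx\,dy
\]
and $\cD_j=\sum_r\cD_{j,r}$. A near cell of scale $d$ is \emph{$j$-closed} if all its centers are farther than $L^4d/2$ from $\Gamma_j$. All other cells, including all far cells, are \emph{$j$-open}.
\end{definition}

Trivially $\cD_j\prec\e^2$. The hull of a $j$-closed cell lies inside one gap of $\Gamma_j$.

To estimate $S_\cc$, use the two pairs of Lemma \ref{Lpair}. We have $2E_1E_2E_3E_4\le E_1^2E_2^2+E_3^2E_4^2$ and $P_d*P_d\le2\cP_d$, and each further factor $E$ is $\lesssim\e^{1/2}$. For a $j$-open cell these two pairs remain $j$-admissible when their centers are moved by up to $100d$. Hence
\begin{equation}\label{sum}
\sum_{j\text{-open}}S_\cc\prec\cD_j,\qquad\qquad
\sum_{\text{non-neutral}}S_\cc\prec\e^{1/2}\cD_{0,R}\quad\text{if }J=1 .
\end{equation}
The second bound uses that $p\ge5$ in that case.

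\subsection{Motion of the contact sets}

We measure changes of $V_j$ in the seminorm
\[
[V]=\sum_{l\in\Z}w(l)\inf_{c\in\R}\|V-c\|_{L^1(B(l,2))}.
\]
The next lemma shows that closed cells do not move $V_j$ at all.

\begin{lemma}[motion of the envelope]\label{Lmove}
The map $t\mapsto V_j(t)$ is Lipschitz in $[\,\cdot\,]$, and at every time
\[
\limsup_{h\downarrow0}h^{-1}[V_j(t+h)-V_j(t)]\prec\eta_0^{-1}(\cD_j+\tau).
\]
\end{lemma}

\begin{proof}
We first prove a local contraction property. Let $\Psi^1,\Psi^2\in C^1$ have convex envelopes with continuous derivatives $V^1,V^2$, contact sets $\Gamma^1,\Gamma^2$, and gaps of length at most $1$. We claim that
\begin{equation}\label{contr}
\int_{B(l,2)}|V^1-V^2|\le\int_{B(l,3)}|(\Psi^1-\Psi^2)'| .
\end{equation}
Let $(\xi_1,\xi_2)$ be a component of $\{V^1>V^2\}\cap(l-2,l+2)$. If $\xi_2\notin\Gamma^2$, then $V^2$ is constant near $\xi_2$ while $V^1$ is nondecreasing. So $V^1>V^2$ up to the next point of $\Gamma^2$. This can happen only when $\xi_2=l+2$, and we then move $\xi_2$ to that point. In the same way we arrange that $\xi_1\in\Gamma^1$. Since the envelopes lie below the functions and touch them on the contact sets,
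\[
\int_{\xi_1}^{\xi_2}(V^1-V^2)=\big(\Psi^{1**}-\Psi^{2**}\big)\Big|_{\xi_1}^{\xi_2}\le\big(\Psi^1-\Psi^2\big)\Big|_{\xi_1}^{\xi_2}.
\]
The enlarged intervals are disjoint and lie in $B(l,3)$. Summing, we get $\int_{B(l,2)}(V^1-V^2)_+\le\int_{B(l,3)}((\Psi^1-\Psi^2)')_+$. Exchanging the indices and adding gives (\ref{contr}).

The linear flow does not change $\rho$, so $\rho\in C^1([0,T];L^1(w\,d\xi))$. Fix $t$, and let $\dot\rho_{\rm cl}$ be the contribution of the $j$-closed cells to $\partial_t\rho$. By Lemma \ref{Lflux}, the contribution of each such cell is supported in its hull and annihilates affine functions. Hence $\dot\rho_{\rm cl}=U_{\rm cl}''$, where $U_{\rm cl}\in C^1$ has compact support in $\R\setminus\Gamma_j(t)$.

On that support $\Psi_j-\Psi_j^{**}$ has a positive minimum. For small $h$, the function $\Psi_j(t)-h\eta_j^{-1}U_{\rm cl}$ therefore has the same convex envelope and contact set as $\Psi_j(t)$. Apply (\ref{contr}) to this function, plus an arbitrary linear function, and to $\Psi_j(t+h)$.

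The dual of $L^1(B(l,3))$ modulo constants consists of the derivatives of Lipschitz functions supported in $B(l,3)$. Integrating by parts and summing over $l$ with the weights $w(l)$ gives
\[
[V_j(t+h)-V_j(t)]\lesssim\eta_j^{-1}\sup_{|b|+|b'|\le w}\int b\,\big(\rho(t+h)-\rho(t)-h\dot\rho_{\rm cl}\big)d\xi .
\]
Up to $o(h)$, the integral is $h$ times the contribution of the open cells and of $g$. By Lemma \ref{Lflux}, (\ref{sum}) and (\ref{eq}), this contribution is $\prec\cD_j+\tau$. The same computation without subtracting $\dot\rho_{\rm cl}$ gives the Lipschitz continuity.
\end{proof}

\section{Wave interaction functional}

The following proposition is the main estimate of the paper.

\begin{proposition}[interaction estimate]\label{Pmain}
Let $0\le j<j_*$, let $r$ be a scale, and put $\vartheta=\min(\eta_0,\e/r)$. There is a function $G(t)$ such that
\begin{equation}\label{rec}
\int_0^T\cD_{j,r}\,dt\prec\sup_{[0,T]}|G|+\vartheta\int_0^T\cD_{j+1}\,dt+T\tau
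\end{equation}
and $|G|\prec\e^2$. If $r=R$, then also $|G|\prec\e\int_{|\xi-\xi_*|\ge R}w\rho$ for every $\xi_*\in\R$.
\end{proposition}

The proof occupies Sections 6.1--6.5. Throughout it, $V=V_{j+1}$ and $\Gamma=\Gamma_{j+1}$, and ``open'' and ``closed'' refer to the index $j+1$.

\subsection{Adapted windows and the functional}

For $\alpha\in r\Z$ let $\bar V_\alpha$ be the mean of $V$ over $B(\alpha,r)$, and put
\[
\lambda_\alpha=\frac{100}r\int\chi\Big(\frac{\xi-\alpha}{10r}\Big)(1-V')\,d\xi,\qquad
\phi_\alpha=\chi(\lambda_\alpha)\,\chi\Big(\frac{V-\bar V_\alpha}{2r}\Big),\qquad f_\alpha=\phi_\alpha(D)z .
\]
The window $\phi_\alpha$ is \emph{constant on every gap} and satisfies $|\phi_\alpha'|\lesssim1/r$. It vanishes identically unless $\lambda_\alpha\le2$.

Suppose $\lambda_\alpha\le3$. Then $|V(\xi)-\bar V_\alpha-(\xi-\alpha)|\le0.03r$ on $B(\alpha,10r)$. Hence $\phi_\alpha$ is supported in $B(\alpha,5r)$, and $\Gamma$ meets every subinterval of $B(\alpha,10r)$ of length $r$. By Lemma \ref{Llow} and $\rho(\R)\lesssim\e$,
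\begin{equation}\label{loc}
\rho(B(\alpha,10r))\prec\vartheta r .
\end{equation}

Suppose $\alpha$ belongs to a $j$-admissible pair. Then $\lambda_\alpha\le1$, by the second bound of Lemma \ref{Llow} if $r<R$ and by (\ref{V}) if $r=R$. So $\phi_\alpha=1$ on $B(\alpha,r)$, and Lemma \ref{Lmult} gives
\begin{equation}\label{dom}
|z_{r,\alpha}|^2\lesssim P_r*|f_\alpha|^2 .
\end{equation}

Let $\mathcal F$ be the Fej\'er kernel of integral $1$ whose Fourier transform is the triangle function on $|\theta|\le r/L^3$. Put $\tilde\cP=\mathcal F*\cP_r$. We have $\mathcal F\lesssim P_{r/L^3}$, and $\mathcal F\gtrsim r/L^3$ on $|x|\le1/r$. Therefore $\cP_r\prec\tilde\cP\prec\cP_r$, and $P_r*\tilde\cP\le2\tilde\cP$ by (\ref{Pois}). Let $\sigma$ be the odd function with
\[
\sigma'=\mathcal F*\sum_{\text{scales }d\le r}(P_d-P_{r_0}).
\]
The Fourier transform of $P_d$ is a constant times $e^{-|\theta|/d}$. It follows that
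\[
|\sigma'-\tilde\cP|\prec\tau,\qquad|\sigma'|\prec\cP_r,\qquad
|\hat\sigma|\prec\kappa(\theta):=\frac{1_{|\theta|\le r/L^3}}{|\theta|+r_0},\qquad\|\kappa\|_{L^1}\prec1 .
\]

Call $\alpha<\alpha'$ \emph{partners} if the pair is $j$-separated and $\min(|\alpha|,|\alpha'|)\le\Lambda$. This relation does not depend on time. The $j$-admissible pairs that are not partners contribute $\prec\Lambda^{-2s}\le\tau$ to $\cD_{j,r}$. Define
\[
G=\sum_{\text{partners}}w_{\alpha\alpha'}\iint\sigma(x-y)|f_\alpha(x)|^2|f_{\alpha'}(y)|^2dx\,dy .
\]
The stated bounds on $G$ follow from $\|\sigma\|_{L^\infty}\prec1$ and the bounded overlap of the windows. For the bound at $r=R$, note that in each pair one window lies in $|\xi-\xi_*|\ge R$.

The variation of $G$ with respect to $|f_\alpha|^2$ is the real function
\[
W_\alpha=\sum_{\alpha'\text{ partner of }\alpha}\operatorname{sgn}(\alpha'-\alpha)\,w_{\alpha\alpha'}\,\sigma*|f_{\alpha'}|^2 .
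\]
It satisfies
\begin{equation}\label{W}
|\hat W_\alpha|\prec\vartheta rw(\alpha)\kappa,\qquad
|W_\alpha'|\prec Y_\alpha:=\sum_{\alpha'\text{ partner of }\alpha}w_{\alpha\alpha'}\cP_r*|f_{\alpha'}|^2 .
\end{equation}
For $r<R$ the first bound follows from (\ref{loc}), as $\alpha$ has $\prec1$ partners and their weights are comparable. For $r=R$ it follows from $\int w\rho\lesssim\e=\vartheta R$. In particular, $\|W_\alpha\|_{L^\infty}\prec\vartheta rw(\alpha)$.

By Lemma \ref{Lmove} and Section 6.3 below, the windows depend continuously on $t$ in the uniform norm, and $G$ is Lipschitz in $t$. Its derivative has four contributions: the linear flow, the motion of the windows, the forcing $g$, and the cells. The forcing contributes $\prec\|z\|_{H^s}\|g\|_{H^s}\prec\tau$. The cells contribute $\sum_\cc\{Z_\cc,A\}$, where
\[
A=\sum\nolimits_\alpha A_\alpha,\qquad A_\alpha=\phi_\alpha(D)W_\alpha\phi_\alpha(D).
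\]

\subsection{The linear flow}

Under the linear flow, $\partial_t|f_\alpha|^2+\partial_x\mathcal J_\alpha=0$. In every band the current $\mathcal J_\alpha$ has the bilinear symbol $(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$. On $B(\alpha,10r)^2$ this symbol equals $\omega'(\alpha)$ plus a function of size $O(r)$ that is smooth on the scale $r$. Hence
\[
\big|\mathcal J_\alpha-\omega'(\alpha)|f_\alpha|^2\big|\lesssim r(P_r*|f_\alpha|)^2\le rP_r*|f_\alpha|^2 .
\]
The derivative of the integral associated with a pair is
\[
\iint\sigma'(x-y)\big(\mathcal J_\alpha(x)|f_{\alpha'}(y)|^2-|f_\alpha(x)|^2\mathcal J_{\alpha'}(y)\big)dx\,dy .
\]
Replacing $\sigma'$ by $\tilde\cP$ costs $\prec\tau$ in total. For partners we have
\[
\omega'(\alpha')-\omega'(\alpha)\gtrsim\Lambda^{-3}Lr=\Lambda r .
\]
Since $P_r*\tilde\cP\le2\tilde\cP$, this velocity difference dominates the errors of size $O(r)$ in the currents. The linear flow therefore contributes to $dG/dt$ at most an error $\prec\tau$ minus the nonnegative quantity
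\[
\mathcal Q=r\sum_{\text{partners}}w_{\alpha\alpha'}\iint\tilde\cP(x-y)|f_\alpha(x)|^2|f_{\alpha'}(y)|^2dx\,dy .
\]
By (\ref{dom}) and (\ref{Pois}), $\cD_{j,r}\prec\mathcal Q+\tau$. It remains to show that the motion of the windows and the cells contribute $\prec\vartheta\cD_{j+1}+\tau$.

\subsection{Motion of the windows}

Keep $z=z(t)$ fixed and replace $V$ by $\tilde V=V(t+h)$. A tilde marks the quantities computed from $\tilde V$. Put
\[
\Delta_\alpha=\inf_c\|\tilde V-V-c\|_{L^1(B(\alpha,20r))},\qquad\text{so that}\quad\sum_\alpha w(\alpha)\Delta_\alpha\lesssim[\tilde V-V].
\]
Integration by parts gives $|\tilde\lambda_\alpha-\lambda_\alpha|\lesssim r^{-2}\Delta_\alpha$, which tends to zero with $h$ uniformly in $\alpha$. So for small $h$ only windows with $\lambda_\alpha,\tilde\lambda_\alpha\le3$ matter, and (\ref{W}) holds for both families of windows.

Let $c_\alpha$ be the mean of $\tilde V-V$ over $B(\alpha,r)$. Then $\|\tilde V-V-c_\alpha\|_{L^1(B(\alpha,20r))}\lesssim\Delta_\alpha$, and
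\[
|\tilde\phi_\alpha-\phi_\alpha|\lesssim\big(r^{-2}\Delta_\alpha+r^{-1}|\tilde V-V-c_\alpha|\big)1_{B(\alpha,5r)} .
\]
By Plancherel's theorem and (\ref{W}), the change of $G$ is
\[
\prec\vartheta r\sum_\alpha w(\alpha)\int|\tilde\phi_\alpha-\phi_\alpha|\,|\hat z|\,(\kappa*|\hat z|)\,d\xi .
\]
Here we used $\kappa(m_n\theta)\le\kappa(\theta)$. Furthermore, $|\hat z|(\kappa*|\hat z|)\le\|\kappa\|_{L^1}\rho+\kappa*\rho$.

Apply Lemma \ref{Llow}, using (\ref{wt}) between two contact points in $B(\alpha,10r)$ that enclose $B(\alpha,5r)$. It shows that each integral above is $\prec\eta_0\Delta_\alpha/r$. The change of $G$ is thus $\prec\vartheta\eta_0[\tilde V-V]$. By Lemma \ref{Lmove}, the motion of the windows contributes $\prec\vartheta(\cD_{j+1}+\tau)$.

\subsection{Cells of large scale}

Let $\cc$ have scale $d\ge r/L^3$. This includes all far cells. Every point in the support of a window lies within $r\le L^3d$ of $\Gamma$. Hence $\{Z_\cc,A\}=0$ if $\cc$ is closed.

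Expanding each $W_\alpha$ in a Fourier integral gives
\[
A=\int\kappa(\theta)e^{i\theta x}b_\theta(D)\,d\theta .
\]
Here $b_\theta$ is diagonal, and its $n$-th entry is a constant times
\[
\sum_\alpha\frac{\hat W_\alpha(\theta)}{\kappa(\theta)}\phi_\alpha(\xi+\theta/m_n)\phi_\alpha(\xi).
\]
By (\ref{W}), $|b_\theta|+r|b_\theta'|\prec\vartheta rw$. Since $r\prec d$, also $|b_\theta|+d|b_\theta'|\prec\vartheta dw$.

As $|\theta|\le d$, in the $i$-th slot we may cut $b_\theta$ off smoothly outside $B(\alpha_i,2d)$. Lemma \ref{Lmult} and (\ref{cell}) then give $|\{Z_\cc,A\}|\prec\vartheta S_\cc$. By (\ref{sum}), these cells contribute $\prec\vartheta\cD_{j+1}$.

\subsection{Cells of small scale}

Let $\cc$ have scale $d<r/L^3$. Then $\cc$ is near, hence neutral, and its hull is much shorter than $r$. It meets the supports of $O(1)$ windows. Fix one such window $\alpha$, so that all centers of $\cc$ lie in $B(\alpha,6r)$. We drop the index $\alpha$ from $\phi$, $f$, $W$ and $Y$, and put
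\[
E=E_{r,\alpha},\qquad\tilde E=(P_d*E^2)^{1/2},\qquad\rho_\cc=\rho(B(\alpha_1,L^3d)).
\]
Lemma \ref{Lmult} at the scales $r$ and $d$, together with (\ref{env}) and (\ref{Pois}), gives
\begin{equation}\label{small}
|f|\lesssim E,\qquad E_{d,\alpha_i}\lesssim\tilde E,\qquad E_{d,\alpha_i}^2\lesssim d\rho_\cc,\qquad P_d*Y\prec Y .
\end{equation}
In particular, $\int Y\tilde E^2\prec\int YE^2$.

Split $W=W_\flat+W_\sharp$, where $\hat W_\flat(\theta)=\chi(\theta/d)\hat W(\theta)$. The multiplier $(1-\chi(\theta/d))/(i\theta)$ has a kernel bounded by $C\jb{dx}^{-2}$. Therefore
\[
|W_\sharp|\prec d^{-1}Y,\qquad|W_\flat'|\prec P_d*Y,\qquad\|W_\flat\|_{L^\infty}\prec\vartheta rw(\alpha).
\]

\emph{The part with $W_\sharp$.} Fill all slots but the $i$-th with $z$. The resulting linear functional is integration against a function $\mathcal X$ with frequencies in $B(\alpha_i,d)$. By (\ref{ker}), $|\mathcal X|\prec\prod_{l\ne i}E_{d,\alpha_l}$. Since $p\ge4$, (\ref{small}) gives $|\mathcal X|\prec d\rho_\cc\tilde E$.

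Move the outer multiplier $\phi(D)$ onto $\mathcal X$. By Lemma \ref{Lmult}, $|\phi(D)\mathcal X|\prec d\rho_\cc\tilde E$. This part of $\{Z_\cc,A_\alpha\}$ is therefore
\[
\prec\int|W_\sharp||f|\,d\rho_\cc\tilde E\,dx\prec\rho_\cc\int YE\tilde E\,dx\prec\rho_\cc\int YE^2dx .
\]

\emph{The part with $W_\flat$.} In the $i$-th slot, only the values of $\hat z$ and $\phi$ in $B(\alpha_i,3d)$ matter. Write both factors $\phi$ as $\phi(\alpha_1)+\phi^1$.

If $\cc$ is closed, then $\phi^1=0$ on the hull, because $\phi$ is constant on gaps. If $\cc$ is open, then $|\phi^1|+d|(\phi^1)'|\prec d/r$ on the hull. By Lemma \ref{Lmult} and (\ref{cell}), the terms containing $\phi^1$ are then $\prec\vartheta S_\cc$. By (\ref{sum}), their total is $\prec\vartheta\cD_{j+1}$.

In the remaining term put $z^i=\chi((D-\alpha_i)/(3d))z$. Since $\sum q_l=0$, formulas (\ref{br}) and (\ref{ker}) show that this term equals
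\[
i\phi(\alpha_1)^2\iint\Upsilon(y)\sum_lq_l\big(W_\flat(x-y_l)-W_\flat(x)\big)\prod_iz^i_{n_i,\zeta_i}(x-y_i)\,dy\,dx .
\]
We have $|W_\flat(x-y_l)-W_\flat(x)|\prec d^{-1}\jb{dy_l}^3(P_d*Y)(x)$. By (\ref{env}) and (\ref{small}), the term is
\[
\prec d^{-1}\int Y\prod_iE_{d,\alpha_i}\,dx\prec\rho_\cc\int YE^2dx .
\]

\emph{Summation.} For each $d$, the intervals $B(\alpha_1,L^3d)$ of the cells under consideration have overlap $\prec1$ and lie in $B(\alpha,10r)$. By (\ref{loc}), $\sum_\cc\rho_\cc\prec\vartheta r$. Moreover,
\[
r\sum_{\alpha:\ \phi_\alpha\not\equiv0}\int Y_\alpha E_{r,\alpha}^2\,dx\lesssim\cD_{j+1}.
\]
Indeed, $|f_{\alpha'}|\lesssim E_{r,\alpha'}$, and the centers of nonzero windows lie within $r$ of $\Gamma$. So a pair of partners with nonzero windows is $(j+1)$-admissible even after its centers are moved by up to $100r$.

The cells of small scale thus contribute $\prec\vartheta\cD_{j+1}$. Altogether, $\mathcal Q+dG/dt\prec\vartheta\cD_{j+1}+\tau$ for almost every $t$. Integrating in time proves Proposition \ref{Pmain}. \qed

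\subsection{Iteration}

Sum (\ref{rec}) over the scales and use $\vartheta\le\e^{\delta/2}$ and $T\tau\le\e^5$. We obtain
\[
\int_0^T\cD_j\,dt\le C\Lambda^{C'}\e^2+\e^{\delta/4}\int_0^T\cD_{j+1}\,dt,\qquad0\le j<j_* .
\]
Now $\int_0^T\cD_{j_*}dt\le\e^{-K}$ and $(j_*-1)\delta/4\ge K+2$. Iterating, we conclude that
\begin{equation}\label{total}
\int_0^T(\cD_0+\cD_1)\,dt\prec\e^2 .
\end{equation}

\section{Preservation of the spectrum and of wavepackets}

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

Let $|b|+|b'|\le w$. Let $V=V_0$, and let $\bar V_l$ be the mean of $V$ over $B(l,1)$. We replace $b$ by the adapted test function
\[
\tilde b(\xi)=\sum_{l\in\Z}(b\psi_{1,l})\big(l+V(\xi)-\bar V_l\big).
\]
By (\ref{V}), the $l$-th term is supported in $B(l,3/2)$, and
\[
|\tilde b-b|\lesssim\e^{1-\delta/2}w,\qquad|\tilde b|+|\tilde b'|\lesssim w .
\]
Also, $\tilde b$ is constant on the gaps of $\Gamma_0$.

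Put $\rho^\Pi=|\Pi\hat z|^2\le\rho$, and differentiate $\int\tilde b\rho^\Pi$ in time. By Lemma \ref{Lflux}, the $0$-closed cells contribute nothing. By the same lemma and (\ref{sum}), the open cells and $g$ contribute $\prec\cD_0+\tau$.

Replacing $V(t)$ by $V(t+h)$ changes the integral by $\lesssim\eta_0[V(t+h)-V(t)]$. This follows from (\ref{wt}) with $h=\rho$, applied between contact points in $B(l,2)$ that enclose $B(l,3/2)$. By Lemma \ref{Lmove}, the motion of $V$ therefore also contributes $\prec\cD_0+\tau$.

Integrating and using (\ref{total}), we get
\begin{equation}\label{frz}
\Big|\int b\,\big(\rho^\Pi(t)-\rho^\Pi(0)\big)d\xi\Big|\prec\e^{2-\delta/2}\qquad\text{whenever }|b|+|b'|\le w .
\end{equation}
Since $\|z-a\|_{H^s}\prec\e$, passing from $z$ to $a$ costs $\prec\e^{3/2}\sup|b|/w$. This proves (\ref{main}) on $[0,T]$ under the assumption (\ref{boot}).

Taking $b=w$ in (\ref{main}) gives $\|a(t)\|_{H^s}^2\le2\e$ on $[0,T]$. By continuity, (\ref{boot}) holds with $T=\e^{-K}$. Theorem \ref{T1} is proved.

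For Corollary \ref{C1}, let $b_l$ be the trapezoidal function equal to $1$ on $B(\xi_l,\ell)$ and to $0$ outside $B(\xi_l,2\ell)$. For $b=1-\sum b_l$ and for $b=\sum\pm b_l$, the right side of (\ref{main}) is at most $\e^{1+\varkappa/2}$. The first choice gives
\[
\int\Big(1-\sum\nolimits_l b_l\Big)|\hat a(t)|^2d\xi\le(\nu+\e^{\varkappa/2})\e .
\]
This bounds both the action outside $\bigcup_l B(\xi_l,2\ell)$ and $\sum_l\big|\mathcal N_l(t)-\int b_l|\hat a(t)|^2\big|$. The second choice then gives the bound on $\sum_l|\mathcal N_l(t)-\mathcal N_l(0)|$. \qed

\subsection{Proof of Theorem \ref{T2}}

We use the preceding results with $\delta=1/10$, with $K+1$ in place of $K$, and with $C_0\e$ in place of $\e$. Constants may now depend on $k_*$ and $C_0$.

\emph{Step 1: conservation of the action.} Let $b=w\min(1,|\xi-k_*|^2)$. By (\ref{hyp}) and the Cauchy--Schwarz inequality,
\[
\int b|\hat a(0)|^2d\xi\lesssim X(a(0))^{1/2}\|a(0)\|_{H^{2s}}\lesssim\e^2 .
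\]
Hence $\int b\rho(0)\prec\e^2$. By (\ref{frz}), $\int b\rho(t)\prec\e^{2-\delta/2}$.

Apply Proposition \ref{Pmain} with $j=0$ and $r=R$. Now $|G|\prec\e^{3-\delta/2}$ and $\vartheta\prec\e$. Together with (\ref{total}), this gives $\int_0^T\cD_{0,R}\,dt\prec\e^{3-\delta/2}$.

Neutral cells conserve $\|z\|_{L^2}^2$. By Lemma \ref{Lflux} and the second bound in (\ref{sum}), the non-neutral cells and $g$ change it by $\prec\e^{7/2-\delta/2}$. The energy and the momentum are conserved. Writing $\mathcal L=X(z)+Z(z)$, we conclude that
\begin{equation}\label{cons}
\big|\|z(t)\|_{L^2}^2-\|z(0)\|_{L^2}^2\big|+|\mathcal L(t)-\mathcal L(0)|\lesssim\e^{13/4}.
\end{equation}
Indeed, $\mathcal L$ equals $H-\mathcal R$ minus a fixed linear combination of the momentum and $\|z\|_{L^2}^2$.

\emph{Step 2: estimates for narrow functions.} Let $\|y\|_{H^s}^2\lesssim\e$ and $X(y)\le C_2\e^3$, with $C_2$ fixed. Split $y=y_1+y_2$, where $\hat y_1$ is the restriction of $\hat y$ to $B(k_*,1)$. Interpolation for $y_1$, and a further splitting of $y_2$ at $|\xi|=\Lambda$, give
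\begin{equation}\label{nar}
\|\hat y_1\|_{L^1}\le C\e^{1/4}X(y)^{1/4},\qquad\|\hat y_2\|_{L^1}+\|y_2\|_{H^1}\prec\e^{3/2}.
\end{equation}
Here $C$ does not depend on $C_2$.

By Lemma \ref{Lres}, $Z_3$ and the non-neutral part of $Z_4$ are supported where three frequencies exceed $2\Lambda$. They are therefore $\prec\tau$. The terms of degree $p\ge5$ are $\prec\|y\|_{L^2}^2\|\hat y\|_{L^1}^3\prec\e^4$.

On any fixed compact set of frequencies, the cutoffs in the cubic step of Proposition \ref{Pnf} are inactive for small $\e$. Hence the values of the neutral symbols of $Z_4$ at $(k_*,k_*,k_*,k_*)$ do not depend on $\e$. Replacing these symbols by their values there makes an error
\[
\prec X(y)^{1/2}\|y\|_{L^2}\|\hat y\|_{L^1}^2\prec\e^4 .
\]
So, for a real constant $\mu_*=\mu_*(k_*)$,
\begin{equation}\label{Z4}
Z(y)=\mu_*\|y\|_{L^4}^4+o(\e^3).
\end{equation}

For the same reason, the symbols of $\Phi_2$ are bounded independently of $\e$ on the frequencies of $y_1$. Therefore
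\[
\|\Phi_2(y_1)\|_{H^1}\lesssim\|\hat y_1\|_{L^1}\|y_1\|_{L^2}\lesssim\e^{3/2}.
\]
By (\ref{nar}) and (\ref{Phi}), all other terms of $\Phi^{\pm1}(y)-y$ are $\prec\e^2$ in $H^1$. Hence
\begin{equation}\label{back}
\|\Phi^{\pm1}(y)-y\|_*\lesssim1 .
\end{equation}

\emph{Step 3: coercivity.} By (\ref{hyp}), (\ref{back}) and (\ref{Z4}), $X(z(0))+|\mathcal L(0)|\le C\e^3$. As long as $X(z(t))\le C_2\e^3$, estimates (\ref{cons})--(\ref{Z4}) give
\[
X(z)\le C\e^3+C\|z\|_{L^2}^2\|\hat z\|_{L^1}^2\le C\e^3+C\e^{3/2}X(z)^{1/2}.
\]
Here $C$ is independent of $C_2$, provided $\e$ is small in terms of $C_2$. For large $C_2$ this improves the assumed bound, which therefore holds for all $|t|\le\e^{-K}$. Applying (\ref{back}) once more gives $\|a(t)\|_*\le C_1$. \qed

\subsection{Proof of Theorem \ref{T3}}

Let $k_*=0$. At zero frequency, the symbols transform under the cubic normal form step exactly as the coefficients of the oscillator $\ddot u+u+F'(u)=0$ do. So $\mu_*$ is the classical first Birkhoff coefficient of this oscillator, which is $\mu_0$. Moreover,
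\[
X(\Phi_2(y_1))^{1/2}\lesssim\|\partial_x\Phi_2(y_1)\|_{L^2}\lesssim\|\hat y_1\|_{L^1}\|\partial_xy_1\|_{L^2}\lesssim\e^{5/2}.
\]
Hence (\ref{back}) improves to $\|z(t)-a(t)\|_*=o(1)$, uniformly for $|t|\le\e^{-K}$.

We use the theorem of Cazenave and Lions \cite{CL}, \cite[Chapter 8]{Caz}. It states that for $\mu_0<0$, the minimizers of $\mathcal H$ on $\{A\in H^1:\|A\|_{L^2}=\|Q\|_{L^2}\}$ are the functions $e^{i\theta}Q(\cdot-y)$, and that every minimizing sequence approaches this set in $H^1$.

Suppose Theorem \ref{T3} fails. Then there is a sequence of solutions with $\e\to0$ and $\|a(0)-\e Q(\e\,\cdot)\|_*\to0$, together with times $|t|\le\e^{-K}$ at which the distance in the theorem exceeds $\nu$. By (\ref{nar}) and (\ref{Z4}), at time zero we have
\[
\e^{-1}\|z\|_{L^2}^2\to\|Q\|_{L^2}^2,\qquad\e^{-3}\mathcal L\to\mathcal H(Q).
\]
By (\ref{cons}), the same limits hold at the times $t$.

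Write $z(t)=\e A(\e\,\cdot)+z'$, where the first term contains the frequencies $|\xi|\le\e^{1/2}$ and $z'$ contains the rest. Since $X(z)\lesssim\e^3$, the functions $A$ are bounded in $H^1$, and
\[
\|z'\|_{L^2}^2\lesssim\e^2,\qquad\|\hat z'\|_{L^1}=o(\e).
\]
For $|\xi|\le\e^{1/2}$ we have $\omega(\xi)-1=\frac12\xi^2(1+o(1))$. Using (\ref{Z4}), we obtain
\[
\|A\|_{L^2}\to\|Q\|_{L^2},\qquad\mathcal H(A)+\e^{-3}X(z')\to\mathcal H(Q).
\]
Normalizing the $L^2$ norm of $A$ changes $\mathcal H(A)$ by $o(1)$. The theorem of Cazenave and Lions therefore gives $X(z')=o(\e^3)$, and shows that $A$ approaches the orbit of $Q$ in $H^1$.

Since $\omega(\xi)-1\le\xi^2/2$, it follows that $z(t)$ approaches the orbit of $\e Q(\e\,\cdot)$ in the norm $\|\cdot\|_*$. The same is then true of $a(t)$. This contradicts the choice of the times $t$ and completes the proof. \qed

\end{document}
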